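\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Invariant multilinear forms for the archimedean general linear groups and chains of roots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The dimension of the space of invariant multilinear forms is determined for any finite family of irreducible degenerate principal series of $GL_n(\mathbb R)$, $GL_n(\mathbb C)$ or $GL_n(\mathbb H)$, at all values of the parameters. This covers the whole unitary dual of $GL_n(\mathbb C)$. The dimension is $0$, $1$ or $\infty$, and the case that occurs is decided by chains of roots of a Kac-Moody algebra. The proof rests on a Bernstein-Sato identity on matrix space and on an exact description of the singular distributions which appear at resonant parameters.
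\end{abstract}

\noindent{\footnotesize 2020 Mathematics Subject Classification: 22E46, 43A85, 16G20, 17B67}

\section*{Introduction}

Let $F$ be $\mathbb R$, $\mathbb C$ or the algebra $\mathbb H$ of quaternions, and let $G=GL_n(F)$. A continuous character $\chi$ of $F^\times$, unitary or not, defines a character of each $GL_m(F)$ through the (Dieudonn\'e) determinant. If $n=m_1+\dots+m_r$, a \emph{degenerate principal series} of $G$ is a smooth representation
\[\pi=\chi_1\times\dots\times\chi_r\ ,\]
obtained by normalized induction from characters $\chi_j$ of the blocks $GL_{m_j}(F)$ of an upper triangular parabolic subgroup. Every irreducible unitary representation of $GL_n(\mathbb C)$ has such a $\pi$ as its space of smooth vectors (\cite{vo}). Given $\pi_1,\dots,\pi_p$ of this kind, we ask for the dimension of the space of continuous $G$-invariant $p$-linear forms on $\pi_1\times\dots\times\pi_p$.

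For $n=2$ and $p=3$, this is the problem of conformally invariant trilinear forms on the spheres of dimension $1$, $2$ and $4$. It was studied by Oksak, Molchanov and Loke (\cite{ok}, \cite{mo}, \cite{lo}). For general spheres, Clerc and \O rsted proved generic uniqueness (\cite{co}), Beckmann and Clerc computed the most singular residues by means of a Bernstein-Sato identity (\cite{bc}), and Clerc completed the classification (\cite{c1}, \cite{c2}). The difficulty lies in the \emph{singular} forms, which are carried by small orbits and involve transverse derivatives.

For $n\geq 3$, triple products no longer have finite multiplicities in general (\cite{km}), and $G$ usually has infinitely many orbits on the product of the flag manifolds. Some families are well understood, notably the one coming from Rankin-Selberg theory (\cite{sz}). We know of no general criterion in the literature, either for existence or for uniqueness.

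Such a criterion is given here for all $n$, all $p$, all block sizes and all characters for which the $\pi_j$ are irreducible (Theorem \ref{main}). The block sizes define a star-shaped graph and a vector $\alpha$ in its root lattice, and the characters define a weight $\lambda$. A \emph{chain} is an ordered decomposition of $\alpha$ into multiples of positive roots, with one equation on $\lambda$ for each term (Definition \ref{defchain}). The space of invariant forms has dimension
\[
\begin{cases}
0&\text{if there is no chain,}\\
1&\text{if there are chains and they all involve real roots only,}\\
\infty&\text{if some chain involves an imaginary root.}
\end{cases}
\]
For spherical representations, the existence of a chain is the condition of Kac and Kazhdan (\cite{kk}) for the composition factors of a Verma module. The result is a special case of a theorem on semi-invariant distributions on the representation space of any quiver without loops (Theorem \ref{quiver}).

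Star-shaped graphs were used by Crawley-Boevey for the Deligne-Simpson problem (\cite{cb}), which can be viewed as the classical limit of ours. Their legs go back to \cite{kp}, and reduction by reflections is the principle of Katz's algorithm (\cite{katz}). Over finite fields, their roots govern tensor product multiplicities (\cite{hlr}, \cite{le}, \cite{sc}). An algorithm related to ours is used in physics for partition functions of quiver gauge theories (\cite{gh}). Our local tool is the theta lift for the pair $(GL_k,GL_n)$, on which see \cite{fsx}, \cite{th}. Its study through $K$-types follows Howe and Zhu (\cite{ho}, \cite{zh}). The main step is Theorem \ref{vertex}: at a resonant parameter, the full lift of a character of $GL_k$ is \emph{isomorphic} to the full lift of a character of a smaller group. This accounts for all singular distributions at once, and no analysis of orbits or of transverse derivatives is needed.

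Section 1 contains the combinatorics of chains. Section 2 establishes the Bernstein-Sato identity, and Section 3 treats the resonant parameters. The theorem on quivers is proved in Section 4 and applied to multilinear forms in Section 5. Section 6 discusses complements and limits of the method.

\section{Chains of roots}

Let $\mathbb A$ be the group of continuous characters of $F^\times$. For $g\in GL_m(F)$, let $|g|$ be the Jacobian of $g$ on $F^m$. The characters $|\cdot|^s$, $s\in\mathbb C$, are called \emph{unramified}. When characters serve as weights, we write $\mathbb A$ additively and identify $s$ with $|\cdot|^s$, so that $\mathbb Z\subset\mathbb C\subset\mathbb A$. The group $\mathbb A$ is $\mathbb C\times\mathbb Z/2$, $\mathbb C\times\mathbb Z$ or $\mathbb C$, for $F=\mathbb R,\mathbb C,\mathbb H$ respectively.

Consider a finite graph without loops, with vertex set $I$ and $a_{ij}$ edges between $i$ and $j$. On $\mathbb Z^I$, with basis $(e_i)$, set
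\[(e_i,e_j)=2\delta_{ij}-a_{ij},\qquad q(\beta)=\tfrac12(\beta,\beta),\qquad s_i\beta=\beta-(\beta,e_i)e_i\ .\]
Let $W$ be the group generated by the $s_i$. The \emph{real roots} are the $W$-conjugates of the $e_i$. A nonzero $\beta\in\mathbb N^I$ is \emph{fundamental} if its support is connected and $(\beta,e_i)\leq0$ for all $i$. The \emph{positive imaginary roots} are the $W$-conjugates of the fundamental vectors; they lie in $\mathbb N^I$. Every root has connected support, and $s_i$ permutes the positive real roots other than $e_i$ (\cite{kac}, Chapter 5).

Let $\alpha\in\mathbb Z^I$ and $\lambda=(\lambda_i)\in\mathbb A^I=\Hom(\mathbb Z^I,\mathbb A)$. For $\beta\in\mathbb Z^I$, put
\[\mu_\beta=\lambda+(\tfrac12\alpha-\beta,\,\cdot\,)\in\Hom(\mathbb Z^I,\mathbb A)\ .\]

\begin{definition}\label{defchain}
A pair $\beta\to\beta+\gamma$ is a \emph{real step} if $\gamma=m\rho$, where $\rho$ is a positive real root, $m\geq1$ is an integer and $\mu_\beta(\rho)=m$. It is an \emph{imaginary step} if $\gamma$ is a positive imaginary root and $\mu_\beta(\gamma)=q(\gamma)$. A \emph{path} is a finite, possibly empty, sequence of consecutive steps, and a \emph{chain} is a path from $0$ to $\alpha$.

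Set $N(\alpha,\lambda)=0$ if there is no chain, $N(\alpha,\lambda)=\infty$ if some chain contains an imaginary step, and $N(\alpha,\lambda)=1$ otherwise.
\end{definition}

Let $i$ be a vertex with $(\alpha,e_i)\geq0$. Observe that $\mu_0(e_i)-\mu_\alpha(e_i)=(\alpha,e_i)$. We call $i$ \emph{resonant} if $\mu_0(e_i)$ and $\mu_\alpha(e_i)$ are integers and $\mu_0(e_i)>0>\mu_\alpha(e_i)$. The \emph{reduction of $(\alpha,\lambda)$ at $i$} is
\begin{equation}\label{move}
(\alpha',\lambda')=
\begin{cases}
(s_i\alpha,\ \lambda\circ s_i)&\text{if $i$ is not resonant,}\\
\big(\alpha-je_i,\ \lambda+\frac j2(e_i,\,\cdot\,)\big),\quad j=-\mu_\alpha(e_i),&\text{if $i$ is resonant.}
\end{cases}
\end{equation}
When $(\alpha,e_i)>0$, the reduction strictly decreases the sum of the coordinates of $\alpha$.

\begin{proposition}\label{comb}
$N(\alpha',\lambda')=N(\alpha,\lambda)$.
\end{proposition}

\begin{proof}
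If $\mu_0(e_i)\notin\mathbb Z$, no step is a multiple of $e_i$, and $s_i$ exchanges the chains for $(\alpha,\lambda)$ with those for $(\alpha',\lambda')$.

Assume $\mu_0(e_i)\in\mathbb Z$. We argue as for the lifting property of the Bruhat order. Define an involution by $s\cdot\beta=\beta+\mu_\beta(e_i)e_i$. Then
\[\mu_{s\cdot\beta}=\mu_\beta\circ s_i,\qquad s\cdot(\beta+\gamma)=s\cdot\beta+s_i\gamma\ .\]
So $s$ carries a step which is not a multiple of $e_i$ to a step of the same kind. Write $\{\beta,s\cdot\beta\}=\{\beta^+,\beta^-\}$, with $\mu_{\beta^+}(e_i)\geq0$. Either $\beta^+=\beta^-$ or $\beta^+\to\beta^-$ is a real step, and all steps along $e_i$ have this form.

Let $\beta\to\eta$ be any other step. Each of $\beta^\pm$ is the source of one of the steps $\beta\to\eta$, $s\cdot\beta\to s\cdot\eta$, and each of $\eta^\pm$ is the target of one of them. Adding a step along $e_i$ if necessary, we get a path from $\beta^+$ to $\eta^+$ and a path from $\beta^-$ to $\eta^-$. By concatenation:

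\smallskip
$(*)$ a path from $\beta$ to $\eta$ yields paths from $\beta^+$ to $\eta^+$ and from $\beta^-$ to $\eta^-$, with the same number of imaginary steps.
\smallskip

If $i$ is not resonant, the chains for $(\alpha',\lambda')$ are, up to translation, the paths from $s\cdot0$ to $s\cdot\alpha$. The pairs $(0,\alpha)$ and $(s\cdot0,s\cdot\alpha)$ are $(0^+,\alpha^+)$ and $(0^-,\alpha^-)$ in some order, so $(*)$ applies in both directions.

If $i$ is resonant, the reduction does not change $\mu_0$, and $0=0^+$, $\alpha=\alpha^-$, $\alpha'=\alpha^+$. A path from $0$ to $\alpha$ yields one from $0$ to $\alpha'$ by $(*)$. Conversely, a path from $0$ to $\alpha'$ can be followed by the real step $\alpha'\to\alpha$.
\end{proof}

\begin{proposition}\label{combend}
Let $\alpha\in\mathbb N^I$ be nonzero, with $(\alpha,e_i)\leq0$ for all $i$. Write $\alpha=\sum_c\alpha^c$ according to the connected components of its support. Then $N(\alpha,\lambda)=\infty$ if $\lambda(\alpha^c)=0$ for all $c$, and $N(\alpha,\lambda)=0$ otherwise.
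\end{proposition}

\begin{proof}
The $\alpha^c$ are fundamental and mutually orthogonal, and $\lambda(\alpha^c)=\mu_0(\alpha^c)-q(\alpha^c)$. If these values vanish, the $\alpha^c$ are the imaginary steps of a chain.

Conversely, every step $\beta\to\beta+\gamma$ satisfies $\mu_\beta(\gamma)=q(\gamma)$, which means that it preserves $\mu_0(\beta)-q(\beta)$. In a chain, $\gamma$ is supported in a single component. Hence each quantity $\mu_0(\beta^c)-q(\beta^c)$ is preserved, and $\lambda(\alpha^c)=0$.
\end{proof}

\section{A Bernstein-Sato identity on matrix space}

In this section and the next, $X=\Mat_{n\times k}(F)$, $G=GL_n(F)$ and $H=GL_k(F)$. The group $G\times H$ acts on the Schwartz space $\mathcal S(X)$ by
\[\omega(g,h)\varphi(x)=|g|^{-k/2}\,|h|^{n/2}\,\varphi(g^{-1}xh)\ .\]
By a \emph{Casselman-Wallach representation} we mean a smooth Fr\'echet representation of moderate growth whose $K$-finite vectors form an admissible, finitely generated $(\mathfrak g,K)$-module. It is determined by that module (\cite{bk}).

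Let $\pi$ be such a representation of $H$. Define $\Theta_k(\pi)$ to be the largest Hausdorff quotient of $\mathcal S(X)\,\widehat\otimes\,\pi$ on which $H$ acts trivially. It is a representation of $G$, and its dual consists of the continuous $H$-invariant bilinear forms $T(\varphi,v)$.

Put $(n',k')=(n,k)$ if $F=\mathbb R$ or $\mathbb C$, and $(n',k')=(2n,2k)$ if $F=\mathbb H$. View $x\in X$ as a complex $n'\times k'$ matrix $(x_{ia})$, and let $\partial_{ia}$ be the dual derivatives (the holomorphic ones if $F=\mathbb C$). Set $E_{ab}=\sum_ix_{ia}\partial_{ib}$. The operators $E_{ab}+\frac{n'}2\delta_{ab}$ give the action through $\omega$ of $\mathfrak{gl}_{k'}(\mathbb C)$, which is the complexified Lie algebra of $H$, or one of its two factors if $F=\mathbb C$. We assume that $\pi$ has an infinitesimal character $z=(z_1,\dots,z_{k'})$ with respect to this algebra.

Let $x_J$ and $\partial_J$ be the maximal minors of $(x_{ia})$ and $(\partial_{ia})$, and let
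\[B_N=\sum_{J_1,\dots,J_N}x_{J_1}\cdots x_{J_N}\,\partial_{J_N}\cdots\partial_{J_1}\ .\]
This operator commutes with $H$.

\begin{proposition}[Bernstein-Sato identity]\label{bs}
For every $H$-invariant form $T$,
\[T(B_N\varphi,v)=b_N(z)\,T(\varphi,v),\qquad b_N(z)=\prod_{m=0}^{N-1}\prod_{a=1}^{k'}\Big(-z_a-\frac{n'-k'+1}2-m\Big)\ .\]
\end{proposition}

\begin{proof}
Capelli's identity states that $B_1=c(E)$, where $c$ is the central element of $U(\mathfrak{gl}_{k'})$ with value $\prod_a(y_a+\frac{k'-1}2)$ at the infinitesimal character $y$. Since $[E_{ab},x_J]=\delta_{ab}x_J$, induction gives $B_N=\prod_{m<N}c(E-m)$. By invariance of $T$, the centre acts through the $E_{ab}$ with the infinitesimal character $y=-z-\frac{n'}2$.
\end{proof}

Let $k\leq n$ and $x_0=\binom{1_k}{0}$. Let $\mathcal S^\circ\subset\mathcal S(X)$ be the closed subspace of functions vanishing to infinite order on the matrices of rank $<k$. For $\varphi\in\mathcal S^\circ$, put
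\begin{equation}\label{zeta}
Z(\varphi\otimes v)(g)=\int_H\big(\omega(g,h)\varphi\big)(x_0)\,\pi(h)v\,dh\ .
\end{equation}
This function belongs to $\pi\times1_{n-k}$, where $1_{n-k}$ is the trivial character of $GL_{n-k}(F)$. The matrices of rank $k$ form a principal $H$-bundle over the Grassmannian. Therefore $Z$ identifies the Hausdorff coinvariants of $\mathcal S^\circ\,\widehat\otimes\,\pi$ with $\pi\times1_{n-k}$.

\begin{theorem}\label{regular}
Assume that $k\leq n$ and $z_a+\frac{n'-k'+1}2\notin-\mathbb N$ for all $a$, where $\mathbb N=\{0,1,\dots\}$. Then $Z$ induces an isomorphism $\Theta_k(\pi)\simeq\pi\times1_{n-k}$.
\end{theorem}

\begin{proof}
A continuous linear map of Fr\'echet spaces with bijective transpose is an isomorphism. So it suffices to show that each continuous invariant form $T^\circ$ on $\mathcal S^\circ\times\pi$ has a unique invariant extension to $\mathcal S(X)\times\pi$.

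Let $\|\varphi\|_M=\max_{|a|\leq M}\sup_x(1+\|x\|)^M|\partial^a\varphi(x)|$ and $P=\sum|x_J|^2$. Choose a smooth function $\theta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Every term of $B_N\varphi$ is divisible by $N$ minors. Hence, for $N>3M$, the functions $\theta(P/\epsilon)B_N\varphi\in\mathcal S^\circ$ converge to $B_N\varphi$ for $\|\cdot\|_M$ as $\epsilon\to0$.

Take $M$ such that $T^\circ$ is continuous for $\|\cdot\|_M$, and extend $T^\circ$ to the closure of $\mathcal S^\circ$ for this norm. The extension is invariant, and $b_N(z)\neq0$. Then $b_N(z)^{-1}T^\circ(B_N\varphi,v)$ is a continuous invariant form on $\mathcal S(X)\times\pi$. It extends $T^\circ$, because Proposition \ref{bs} holds on $\mathcal S^\circ$ as well.

Finally, if an invariant form $T$ vanishes on $\mathcal S^\circ$, then $T(B_N\varphi,v)=0$ for large $N$, and so $T=0$.
\end{proof}

\section{Singular distributions at resonant parameters}

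We now take for $\pi$ a character $\chi$, with no assumption on $k$, $n$ or $\chi$. The dual of $\Theta_k(\chi)$ is the space of tempered distributions $T$ such that $T\circ\omega(h)=\chi(h)^{-1}T$. We agree that $\Theta_k(\chi)=0$ for $k<0$.

Let $K\subset G$ and $L\subset H$ be the standard maximal compact subgroups. Write $\tr$ for the real part of the trace, and set
\[r=x^*x\in\Herm_k(F),\qquad\varphi_0(x)=e^{-\frac12\tr r}\ .\]
Let $\mathcal P$ be the space of complex polynomials on the real vector space $X$. The space $\mathcal P\varphi_0$ is dense in $\mathcal S(X)$.

Define $s\in\mathbb C$ by $\chi(e^A)=|e^A|^s$ for $A\in\Herm_k(F)$, and put $\sigma=(s+\frac n2)\dim_{\mathbb R}F$. Let $E_Af(x)=\frac d{dt}f(xe^{tA})|_{t=0}$. Differentiating the invariance of $T$ gives
\begin{equation}\label{rec}
T\big(\tr(Ar)\,f\,\varphi_0\big)=T\big((E_Af+\sigma\tr(A)f)\,\varphi_0\big),\qquad f\in\mathcal P\ .
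\end{equation}

We use the following facts of classical invariant theory (\cite{ho}, \cite{kv}). One has $\mathcal P=\mathbb C[r]\,\mathcal H$, where $\mathcal H$ is the space of $K$-harmonic polynomials. As a $K\times H$-module, $\mathcal H$ is a sum of irreducible modules, one for each $K$-type which occurs. These modules are listed below, together with the condition for a character of $L$ to occur in them, in which case it occurs once.

\smallskip
$\bullet$ $F=\mathbb R$: the modules are $[\nu]\otimes S_\nu\mathbb C^k$, where the first two columns of $\nu$ have total length $\leq n$. The character $\det^\epsilon$, $\epsilon\in\{0,1\}$, occurs when $\nu=2\kappa+(\epsilon^k)$ for a partition $\kappa$.

$\bullet$ $F=\mathbb C$: the modules are $[\nu,\nu']\otimes S_\nu\mathbb C^k\otimes\overline{S_{\nu'}\mathbb C^k}$, where $\ell(\nu)+\ell(\nu')\leq n$. The character $\det^m$, $m\geq0$, occurs when $(\nu,\nu')=(\kappa+(m^k),\kappa)$, and symmetrically for $m\leq0$.

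$\bullet$ $F=\mathbb H$: the modules are $[\nu]\otimes S_\nu\mathbb C^{2k}$, where $\ell(\nu)\leq n$. The trivial character occurs when $\nu=(\kappa_1,\kappa_1,\kappa_2,\kappa_2,\dots)$.
\smallskip

Denote by $\tau_\kappa$ the $K$-types obtained for the character $\chi^{-1}|_L$. The range of $\kappa$ is
\begin{equation}\label{range}
\begin{cases}\ell(\kappa)\leq\min(k,n/2)&\text{if $\chi$ is unramified,}\\
\ell(\kappa)\leq\min(k,n-k)&\text{otherwise.}\end{cases}
\end{equation}
In the unramified case, $\tau_\kappa$ does not depend on $k$. In both cases, for $k\leq n$, the $K$-types of $\chi\times1_{n-k}$ are the $\tau_\kappa$ with $\ell(\kappa)\leq\min(k,n-k)$, each with multiplicity one (by the Cartan-Helgason theorem if $\chi$ is unramified; see \cite{hl} for the other cases).

\begin{lemma}\label{cyclic}
$\Theta_k(\chi)$ is a Casselman-Wallach representation. Its $K$-types are among the $\tau_\kappa$ satisfying \eqref{range}, and have multiplicity one. It is generated by the type $\tau_\emptyset$, that is, by the image of $\varphi_0$ when $\chi$ is unramified.
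\end{lemma}

\begin{proof}
The operators $E_A$ preserve degrees. By \eqref{rec}, the spaces $\mathcal P\varphi_0$ and $\mathcal H\varphi_0$ therefore have the same image in $\Theta_k(\chi)$. Only polynomials of type $\chi^{-1}$ under $L$ contribute. This proves the statement on $K$-types.

By the first fundamental theorem, the polynomials of this type form a $\mathbb C[xx^*]$-module generated by $\tau_\emptyset$. Here $\tau_\emptyset$ consists of the forms of a fixed degree in the maximal minors of $x$ or of $\bar x$, the degree being $0$ in the unramified case. An element $A\in\Herm_n(F)\subset\mathfrak g$ acts on $\mathcal P\varphi_0$ as multiplication by $\tr(Axx^*)$, plus an operator preserving degrees. Induction on the degree shows that $\tau_\emptyset$ generates the image. Smoothness and moderate growth are inherited from $\mathcal S(X)$.
\end{proof}

\begin{lemma}\label{occur}
If $k\leq n$, every $K$-type of $\chi\times1_{n-k}$ occurs in $\Theta_k(\chi)$.
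\end{lemma}

\begin{proof}
Let $Z_w$ be the integral \eqref{zeta} for the character $\chi_w=\chi|\cdot|^w$. It converges on $\mathcal S(X)$ for large $\Re w$. The integral $Z_w(B_N\varphi)$ converges in a half-plane, and these half-planes exhaust $\mathbb C$ as $N\to\infty$. So Proposition \ref{bs} continues $Z_w$ meromorphically.

For a $K$-type $\tau$ of $\chi\times1_{n-k}$, let $Z_w^\tau:\mathcal S(X)\to\tau$ be the corresponding component in the compact picture. It is not identically zero. Its leading Laurent coefficient at $w=0$ defines a nonzero $K$-map $\Theta_k(\chi)\to\tau$.
\end{proof}

The next lemma produces the singular distributions.

\begin{lemma}\label{restrict}
Let $0\leq l<k$. There is a $G$-map
\[\Theta_k\big(|\cdot|^{l-\frac n2}\big)\longrightarrow|\cdot|^{\frac{l-k}2}\otimes\Theta_l\big(|\cdot|^{k-\frac n2}\big)\]
which sends $\varphi_0$ to $\varphi_0$. It is surjective on $K$-finite vectors.
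\end{lemma}

\begin{proof}
For $y\in\Mat_{n\times l}(F)$, set $R\varphi(y)=\int_L\varphi\big((y,0)h\big)\,dh$. The map $R$ preserves Gaussians and is $G$-equivariant with the stated twist.

Let $T'$ be in the dual of $\Theta_l(|\cdot|^{k-n/2})$, and put
\[f(h)=|h|^{l-\frac n2}\,T'\big((\omega(h)\varphi)(\,\cdot\,,0)\big)\ .\]
For $p=\begin{pmatrix}a&0\\ *&b\end{pmatrix}$ with $a\in GL_l(F)$, one finds $f(ph)=|a|^{l-k}|b|^lf(h)$. This factor is the modulus character of the parabolic subgroup. Hence $\int_Lf=T'(R\varphi)$ is unchanged by right translations of $f$, which says that $T'\circ R$ lies in the dual of $\Theta_k(|\cdot|^{l-n/2})$. Thus $R$ passes to the quotients. Surjectivity follows from Lemma \ref{cyclic}.
\end{proof}

We now show that no other parameter gives rise to additional $K$-types.

\begin{proposition}\label{gram}
Let $\kappa$ have length $t\leq\min(k,n/2)$, and assume $t>n-k$. If $\tau_\kappa$ occurs in $\Theta_k(|\cdot|^s)$, then $s=l-\frac n2$ for an integer $l$ with $t\leq l\leq n-t$.
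\end{proposition}

\begin{proof}
We use matrices over $F\otimes_{\mathbb R}\mathbb C$, and extend $*$ complex linearly in the second factor. Let $\Delta$ be the determinant of Hermitian matrices (Moore's determinant if $F=\mathbb H$). Let $\Delta_j$ be the leading principal minors, and $\Delta_\kappa=\prod_j\Delta_j^{\kappa_j-\kappa_{j+1}}$.

The $t\times n$ matrix $\varepsilon=(1_t,\ 1_t\otimes\sqrt{-1},\ 0)$ satisfies $\varepsilon\varepsilon^*=0$. Put $\zeta=\varepsilon x$ and $h_\kappa=\Delta_\kappa(\zeta\zeta^*)$. Let $\mathcal H_\kappa$ be the space of polynomials in $\zeta$ which transform like $h_\kappa$ under left multiplication of $\zeta$ by lower triangular matrices of $GL_t(F)$. These polynomials are harmonic. They form the highest weight space of $K$-type $\tau_\kappa$ in $\mathcal H$ (\cite{ho}, \cite{kv}). In particular, $\mathcal H_\kappa$ is stable under $H$, and the average over $L$ of $h\in\mathcal H_\kappa$ is a multiple $c(h)h_\kappa$. So
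\[T(h\varphi_0)=c(h)\,T(h_\kappa\varphi_0)\ ,\]
and $\tau_\kappa$ occurs exactly when $T(h_\kappa\varphi_0)\neq0$ for some $T$.

Let $u=n+1-t$. By assumption, $t<u\leq k$. Let $x'$ consist of the first $u$ columns of $x$, and put $r'=x'^*x'$, $\zeta'=\varepsilon x'$. The matrix $(x',\varepsilon^*)$ has $n$ rows and $n+1$ columns, so its Gram determinant vanishes. Hence
\begin{equation}\label{relation}
\Delta\begin{pmatrix}r'&\zeta'^*\\ \zeta'&0\end{pmatrix}\,\Delta_{\kappa-(1^t)}(\zeta\zeta^*)=0\quad\text{in }\mathcal P\ .
\end{equation}
Regard $r'$ and $\zeta$ as independent variables. The first factor transforms like $\Delta(\zeta\zeta^*)$ under $GL_t(F)$. It thus has degree $2t$ in $\zeta$ and degree $u-t$ in $r'$. So the left side of \eqref{relation} is $\sum_jq_j(r)h_j$, where $h_j\in\mathcal H_\kappa$ and the $q_j$ are homogeneous of degree $u-t=n-2t+1$.

Let $q_0$ be homogeneous of degree $m$, and let $h\in\mathcal H_\kappa$. The $E_A$ are derivations preserving both $\mathcal H_\kappa$ and the polynomials in $r$ of a given degree. By \eqref{rec} and induction on $m$,
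\[T(q_0(r)h\varphi_0)=\big(q_0(1_k)\,c(h)\,\sigma^m+\text{lower powers of }\sigma\big)\,T(h_\kappa\varphi_0)\ ,\]
with coefficients independent of $s$ and $T$. Therefore \eqref{relation} gives
\[P(\sigma)\,T(h_\kappa\varphi_0)=0\]
for a fixed polynomial $P$ of degree at most $n-2t+1$. Its coefficient of that degree is
\[(-1)^t\,c\big(\Delta(\zeta'\zeta'^*)\,\Delta_{\kappa-(1^t)}(\zeta\zeta^*)\big)\ .\]
This is not zero. Indeed, evaluate at a matrix $\zeta$ of rank $t$ with entries in $F$. The second factor is positive and $L$-invariant. The first is nonnegative on $\zeta L$, and not identically zero because $u\geq t$.

So $P$ has at most $n-2t+1$ roots. On the other hand, let $t\leq l\leq n-t$. Then $l<k$, and $\tau_\kappa$ occurs in $\Theta_l(|\cdot|^{k-n/2})$ by Lemma \ref{occur}. By Lemma \ref{restrict}, it occurs in $\Theta_k(|\cdot|^{l-n/2})$. These $n-2t+1$ values of $s$ account for all the roots.
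\end{proof}

\begin{theorem}\label{vertex}
Assume $2k\geq n$.

$i)$ If $\chi=|\cdot|^{l-n/2}$ for an integer $l$ with $n-k<l<k$, then
\[\Theta_k(\chi)\simeq|\cdot|^{\frac{l-k}2}\otimes\Theta_l\big(|\cdot|^{k-\frac n2}\big)\ .\]

$ii)$ For every other character,
\[\Theta_k(\chi)\simeq\chi\otimes\Theta_{n-k}(\chi^{-1})\ .\]

When $\chi$ is unramified, the isomorphisms can be chosen to preserve the images of the Gaussians.
\end{theorem}

\begin{proof}
$i)$ We have $n-k<\min(l,n-l)$. By Lemma \ref{cyclic} and Proposition \ref{gram}, every $K$-type $\tau_\kappa$ of $\Theta_k(\chi)$ satisfies $\ell(\kappa)\leq\min(l,n-l)$. If $l<0$, both sides vanish. If $l\geq0$, each such type occurs on the right side, by Lemma \ref{occur}. Since multiplicities are one, the surjection of Lemma \ref{restrict} is injective.

$ii)$ Now every $K$-type satisfies $\ell(\kappa)\leq n-k$. This follows from Proposition \ref{gram} if $\chi$ is unramified, and from \eqref{range} if not. If $k>n$, both sides vanish. Let $k\leq n$. By Lemmas \ref{cyclic} and \ref{occur}, both sides have the same $K$-types as $\chi\times1_{n-k}$. Their generating types $\tau_\emptyset$ also agree, by the identification $\bigwedge^k\mathbb C^n\simeq\det\otimes\bigwedge^{n-k}(\mathbb C^n)^*$.

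Let $\mathcal M=U(\mathfrak g_{\mathbb C})\otimes_{U(\mathfrak k_{\mathbb C})}\tau_\emptyset$. The inclusions of $\tau_\emptyset\varphi_0$ extend to $(\mathfrak g,K)$-maps
\[\iota:\mathcal M\to\mathcal S(X),\qquad\iota'_w:\mathcal M\to\chi_w\otimes\mathcal S(\Mat_{n\times(n-k)}(F))\ ,\]
the second depending polynomially on $w$. Let $Z'_w$ be the analogue of $Z_w$ for $(n-k,\chi_w^{-1})$. After the twist by $\chi_w$, it takes values in $1_{n-k}\times\chi_w$.

For $w$ outside a countable set, the Knapp-Stein operator is an isomorphism of $\chi_w\times1_{n-k}$ onto $1_{n-k}\times\chi_w$. A $(\mathfrak g,K)$-map from $\mathcal M$ to either space is unique up to a scalar, since $\tau_\emptyset$ has multiplicity one. Hence, for each $K$-type $\tau$, the maps $Z_w^\tau\circ\iota$ and $Z'^{\,\tau}_w\circ\iota'_w$ from $\mathcal M$ to $\tau$ are linearly dependent. This remains true identically in $w$. It is therefore true at $w=0$, with $Z^\tau_w$ and $Z'^{\,\tau}_w$ replaced by their leading Laurent coefficients.

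By Lemma \ref{cyclic}, $\mathcal M$ maps onto the $K$-finite vectors of both sides of $ii)$. So the two maps just obtained are nonzero, and they are the projections to the type $\tau$ of these two quotients of $\mathcal M$. They have the same kernel for every $\tau$. Thus the two quotients coincide.
\end{proof}

\section{Semi-invariant distributions on quiver spaces}

Orient the graph of Section 1. For $\alpha\in\mathbb N^I$, the group $G_\alpha=\prod_iGL_{\alpha_i}(F)$ acts by change of basis on
\[X_\alpha=\bigoplus_{i\to j}\Mat_{\alpha_j\times\alpha_i}(F)\ .\]
Let $J(g)$ be the Jacobian of $g$ on $X_\alpha$, and put $\omega(g)\varphi(x)=J(g)^{-1/2}\varphi(g^{-1}x)$. A weight $\lambda$ defines the character $\lambda(g)=\prod_i\lambda_i(g_i)$. Set
\[\mathcal D(\alpha,\lambda)=\{T\in\mathcal S'(X_\alpha)\ ;\ T\circ\omega(g)=\lambda(g)^{-1}T\ \text{ for all }g\in G_\alpha\}\ ,\]
and $\mathcal D(\alpha,\lambda)=0$ if $\alpha\notin\mathbb N^I$. A partial Fourier transform reverses an arrow, commutes with $\omega$ and preserves the Gaussian. So the orientation is immaterial.

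\begin{proposition}\label{red}
If $(\alpha,e_i)\geq0$ and $(\alpha',\lambda')$ is the reduction \eqref{move}, then $\mathcal D(\alpha,\lambda)\simeq\mathcal D(\alpha',\lambda')$.
\end{proposition}

\begin{proof}
Orient all arrows at $i$ away from $i$. Then $X_\alpha=\Mat_{n\times k}(F)\oplus Y$, with $k=\alpha_i$ and $n=\sum_ja_{ij}\alpha_j$, and $2k-n=(\alpha,e_i)$. The group $G'=\prod_{j\neq i}GL_{\alpha_j}(F)$ maps block diagonally to $GL_n(F)$, the factor of index $j$ being repeated $a_{ij}$ times. By the kernel theorem, $\mathcal D(\alpha,\lambda)$ is the space of continuous bilinear forms on $\Theta_k(\lambda_i)\times\mathcal S(Y)$ which transform by $\lambda^{-1}$ under $G'$.

If $\lambda_i=l-\frac n2$, then $\mu_0(e_i)=l+k-n$ and $\mu_\alpha(e_i)=l-k$. So $i$ is resonant exactly in case $i)$ of Theorem \ref{vertex}. In that case, the theorem replaces $k$ by $l$, adds $k-l$ to $\lambda_i$, and adds $\frac12a_{ij}(l-k)$ to $\lambda_j$. In case $ii)$, it replaces $k$ by $n-k$ and $\lambda_i$ by $-\lambda_i$, and adds $a_{ij}\lambda_i$ to $\lambda_j$. These are the two lines of \eqref{move}.
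\end{proof}

When no reduction decreases $\alpha$, the distributions have to be constructed. Three known results will be used.

\smallskip
$(a)$ Let $\alpha$ be fundamental. Over $\mathbb C$, either the generic representation of dimension $\alpha$ has only scalar endomorphisms, or $\alpha=m\delta$, where $\delta$ is the minimal imaginary root of an extended Dynkin diagram. In the second case, the generic representation is a sum of $m$ representations of dimension $\delta$, and its endomorphism algebra is $\mathbb C^m$ (\cite{kacq}).

$(b)$ For a connected complex linear algebraic group acting on a vector space, every character which is trivial on the generic stabilizers is the weight of a nonzero rational semi-invariant. If there is no open orbit, there is a nonconstant rational invariant. Both statements follow from Rosenlicht's theorem (\cite{pv}).

$(c)$ Let $U$ be semialgebraic, let $f_j$ be nonzero real polynomials and let $c_j\in\mathbb C$. Then $1_U\prod_j|f_j|^{c_j+w}$ extends meromorphically to $w\in\mathbb C$ as a tempered distribution (\cite{at}, applied on a compactification).

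\begin{proposition}\label{infinite}
If $\alpha$ is fundamental and $\lambda(\alpha)=0$, then $\mathcal D(\alpha,\lambda)$ has infinite dimension.
\end{proposition}

\begin{proof}
We may assume that $I$ is the support of $\alpha$. Consider the character $\xi(g)=\lambda(g)^{-1}J(g)^{-1/2}$. As a weight, it satisfies $\xi(\alpha)=0$. Choose a basis $\theta_0,\dots,\theta_d$ of $\Hom(\mathbb Z^I,\mathbb Z)$ such that $\theta_j(\alpha)=0$ for $j\geq1$. Then $m=|\theta_0(\alpha)|$ is the greatest common divisor of the $\alpha_i$. Write $\xi=\sum_j\theta_j\xi_j$ with $\xi_j\in\mathbb A$. Since $m\xi_0=0$, the character $\xi_0$ is trivial, except perhaps when $F=\mathbb R$ and $m$ is even, where it may be the sign.

For $F=\mathbb R$ or $\mathbb H$, the complexification of $X_\alpha$ is the complex representation space of dimension $\alpha$ or $2\alpha$. By $(a)$, for $j\geq1$ the algebraic character $\prod_i(\det g_i)^{\theta_j(e_i)}$ is trivial on generic stabilizers; here $\det$ is the reduced norm if $F=\mathbb H$. By $(b)$, it is the weight of a rational semi-invariant $f_j$. If $F\neq\mathbb C$, we may take $f_j$ real, by passing to its real or imaginary part. If $F=\mathbb H$, we regard $\xi_j$ as a power of the absolute value of the reduced norm. When $\xi_0$ is trivial, the function
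\[\Psi=\prod_{j\geq1}\xi_j(f_j)\]
satisfies $\Psi(gx)=\xi(g)\Psi(x)$, and we set $U=X_\alpha$.

Suppose that $\xi_0$ is the sign, and let $\epsilon$ be the character of $G_\alpha$ with weight $\theta_0\xi_0$. Let $U$ be the invariant semialgebraic set of points whose stabilizer lies in $\ker\epsilon$. We claim that $U$ has interior points. If the generic stabilizer is $\mathbb R^\times$, this holds because $m$ is even. If $\alpha=m\delta$, take a sum of $m/2$ generic complex representations $Y_a$ of dimension $\delta$, and view it as a real representation. The tuples $(Y_a,\overline{Y_a})_a$ are Zariski dense among all $m$-tuples. So by $(a)$, its endomorphism algebra is the real algebra $\mathbb C^{m/2}$, which has the minimal dimension $m$. Semisimple algebras are rigid, so nearby points have an isomorphic endomorphism algebra. Their stabilizers are connected, which proves the claim. A semialgebraic choice of one point in each orbit now gives a semialgebraic function $\psi:U\to\{\pm1\}$ with $\psi(gx)=\epsilon(g)\psi(x)$. Multiply $\Psi$ by $\psi$. Again $\Psi(gx)=\xi(g)\Psi(x)$ on $U$.

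Since $q(\alpha)\leq0$ and the central scalars act trivially, there is no open orbit. The values of a nonconstant rational invariant separate $U$ into as many disjoint invariant semialgebraic sets $U_1,\dots,U_M$ with nonempty interior as we wish. Let $f$ be the product of the numerators and denominators of the $f_j$, in lowest terms. It is a semi-invariant polynomial. By $(c)$,
\[T^a_w(\varphi)=\int_{U_a}\varphi(x)\Psi(x)|f(x)|^w\,dx,\qquad1\leq a\leq M,\]
are meromorphic families of distributions. They are semi-invariant for a common weight, which depends holomorphically on $w$ and equals $\lambda$ at $w=0$.

They are independent for large $\Re w$, so $\det\big(T_w^a(\varphi_b)\big)\not\equiv0$ for suitable test functions $\varphi_b$. Multiply them by a power of $w$ to make them holomorphic at $0$. If their values at $0$ are dependent, replace one of them by a vanishing linear combination divided by $w$. This lowers the order of the determinant at $0$, so the process stops. We obtain $M$ independent elements of $\mathcal D(\alpha,\lambda)$.
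\end{proof}

\begin{theorem}\label{quiver}
For every quiver without loops, every $\alpha\in\mathbb N^I$ and every $\lambda\in\mathbb A^I$,
\[\dim\mathcal D(\alpha,\lambda)=N(\alpha,\lambda)\ .\]
If $\lambda$ is unramified and $N(\alpha,\lambda)=1$, the nonzero elements of $\mathcal D(\alpha,\lambda)$ do not vanish on the Gaussian.
\end{theorem}

\begin{proof}
As long as $\alpha\in\mathbb N^I$ and $(\alpha,e_i)>0$ for some $i$, replace $(\alpha,\lambda)$ by its reduction at $i$. Neither side changes, by Propositions \ref{comb} and \ref{red}. After finitely many reductions, one of three cases is reached.

If $\alpha$ has a negative coordinate, both sides are $0$. If $\alpha=0$, both are $1$. Otherwise $\alpha=\sum_c\alpha^c$ is as in Proposition \ref{combend}. The central scalars of each $G_{\alpha^c}$ act trivially on $X_\alpha$, so $\mathcal D(\alpha,\lambda)=0$ unless all the $\lambda(\alpha^c)$ vanish. If they do vanish, tensor products of the distributions of Proposition \ref{infinite} span a space of infinite dimension. This agrees with Proposition \ref{combend}.

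The value $1$ occurs only if the process ends at $\alpha=0$. For unramified $\lambda$, all the isomorphisms used preserve the Gaussian, whence the last statement.
\end{proof}

\section{Application to invariant multilinear forms}

To a degenerate principal series $\pi=\chi_1\times\dots\times\chi_r$ of $GL_n(F)$, with blocks of sizes $m_1,\dots,m_r$, attach the \emph{leg}
\[v_1\longrightarrow v_2\longrightarrow\cdots\longrightarrow v_{r-1}\longrightarrow o\ ,\]
with dimensions and weights
\[\alpha_{v_j}=m_1+\dots+m_j,\qquad\lambda_{v_j}=\chi_j-\chi_{j+1},\qquad\alpha_o=n\ .\]
Given $\pi_1,\dots,\pi_p$, glue their legs at $o$, and let $\lambda_o$ be the sum of their last characters $\chi_r$. This defines a star-shaped quiver and a pair $(\alpha,\lambda)$. The condition $\lambda(\alpha)=0$ says that the centre acts trivially on $\pi_1\otimes\dots\otimes\pi_p$.

Permuting the blocks does not change the distribution character of $\pi$. So the blocks of an irreducible $\pi$ may be put in any order.

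\begin{theorem}\label{main}
Let $\pi_1,\dots,\pi_p$ be irreducible degenerate principal series of $GL_n(F)$. Write each with its blocks in order of nondecreasing size, and let $(\alpha,\lambda)$ be the associated pair. Then
\[\dim\Hom_{GL_n(F)}\big(\pi_1\,\widehat\otimes\cdots\widehat\otimes\,\pi_p,\ \mathbb C\big)=N(\alpha,\lambda)\in\{0,1,\infty\}\ .\]
If all the characters are unramified and this dimension is $1$, the invariant form does not vanish on the product of the spherical vectors.
\end{theorem}

\begin{proof}
Define the exponent $a$ of a character by $\chi=|\cdot|^a\operatorname{sgn}^\epsilon$, $\chi(z)=z^a\bar z^b$ or $\chi=|\cdot|^a$, for $F=\mathbb R,\mathbb C,\mathbb H$ respectively. Say that the blocks are in \emph{dominant order} if the numbers $\Re a_j-\frac{m_j}2$ are nonincreasing.

Suppose first that a leg is in dominant order. Put
\[\sigma_j=(\chi_1\times\dots\times\chi_j)\otimes\chi_{j+1}^{-1},\qquad j<r\ .\]
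Let $c=2$ if $F=\mathbb H$, and $c=1$ otherwise. The entries of the infinitesimal character of $\sigma_j$ lie in the sets $c(a_i-\frac{m_i}2-a_{j+1})+\frac12+\mathbb N$, $i\leq j$. Each entry $z$ therefore satisfies $\Re z+\frac12(c\,m_{j+1}+1)\geq1$. By Theorem \ref{regular}, the lift of $\sigma_j$ to the next vertex is
\[\sigma_j\times1_{m_{j+1}}=(\chi_1\times\dots\times\chi_{j+1})\otimes\chi_{j+1}^{-1}\ .\]
For $j+1<r$, its twist by $\lambda_{v_{j+1}}$ is $\sigma_{j+1}$. Also $\sigma_1=\lambda_{v_1}$. So taking coinvariants successively at $v_1,\dots,v_{r-1}$ turns the Schwartz space of the leg into $\pi\otimes\chi_r^{-1}$. The Gaussian goes to a spherical vector. If all legs are in dominant order, the space of invariant forms is thus $\mathcal D(\alpha,\lambda)$.

It remains to compare the two orders. Starting from the order by size, one reaches a dominant order by exchanging adjacent blocks $(\chi,m)$, $(\chi',m')$ such that
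\[m\leq m',\qquad\Re a-\frac m2<\Re a'-\frac{m'}2\ .\]
Such an exchange acts on $(\alpha,\lambda)$ as the reflection at the vertex $v$ between the two blocks. After the exchange, $(\alpha,e_v)=m'-m\geq0$ and $\mu_\alpha(e_v)=\chi'-\chi-\frac12(m'-m)$. The exponent of this character has positive real part, so $v$ is not resonant. By Proposition \ref{red}, the exchange does not alter $\mathcal D(\alpha,\lambda)$. Theorem \ref{quiver} completes the proof.
\end{proof}

By \cite{vo}, the theorem applies to any $p$ irreducible unitary representations of $GL_n(\mathbb C)$. The number $N(\alpha,\lambda)$ is computed by at most $\sum_i\alpha_i$ reductions \eqref{move}. For generic parameters, it depends only on the block sizes.

\begin{corollary}
Fix the block sizes, and consider unramified characters with $\lambda(\alpha)=0$. Outside a countable union of hyperplanes in this parameter space, the dimension of the space of invariant forms is $1$ if $\alpha$ is a multiple of a real root, $\infty$ if $\alpha$ is an imaginary root, and $0$ otherwise.
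\end{corollary}

\begin{proof}
Every step $\gamma$ satisfies $\lambda(\gamma)\in\frac12\mathbb Z$. Generically this forces $\gamma$ to be proportional to $\alpha$. A positive lattice vector proportional to a real root is a multiple of it, and one proportional to an imaginary root is an imaginary root. In these two cases, $0\to\alpha$ is a step.
\end{proof}

Here are three examples with $p=3$. The representations are assumed irreducible, and $\lambda(\alpha)=0$.

\medskip\noindent
{\bf Example 1.} For principal series of $GL_2(F)$, the graph is $D_4$ and $\alpha$ is its highest root. Then $0\to\alpha$ is a step and there are no imaginary roots, so there is exactly one form up to a scalar. This is the known result for the spheres of dimension $1$, $2$ and $4$.

\medskip\noindent
{\bf Example 2.} Let $n\geq4$ and $\pi_j=\chi_j\times\eta_j$, with blocks $(1,n-1)$. The graph is again $D_4$, and $\alpha=(n;1,1,1)$ is not a root. Reduction at $o$ shows that a form can exist only if $\lambda_o=l-\frac32$ with $0\leq l\leq3$ an integer, and leads to $(l;1,1,1)$. The values $l=0,3$ require $\chi_j\eta_j^{-1}=|\cdot|^{\pm n/2}$, which irreducibility excludes. For $l=1,2$, the new vector is a root. So a form exists exactly when $\eta_1\eta_2\eta_3=|\cdot|^{\pm1/2}$, and it is then unique. For the sign $+$, it is the integral of the pointwise product over projective space.

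\medskip\noindent
{\bf Example 3.} Let $n=4$, with blocks $(1,1,2)$ in each factor, and let $\eta_j$ be the characters of the blocks of size $2$. The graph is $\widetilde E_6$, and $\alpha=\delta+e_o$ is a real root. Reduction at $o$ leads to $\delta$ if $\eta_1\eta_2\eta_3=1$, and to $\delta-e_o$ otherwise. The space of forms has infinite dimension in the first case and dimension $1$ in the second. Both cases occur for unitary representations.

\section{Final remarks}

\noindent
{\bf 1.} Let $\lambda$ be unramified. In the Kac-Moody algebra of the graph, choose a weight $\Lambda$ whose value on the $i$-th simple coroot is $\mu_0(e_i)-1$. Definition \ref{defchain} is then the condition of \cite{kk}, Theorem 2. Hence a nonzero invariant form exists if and only if the simple module $L(\Lambda-\alpha)$ is a subquotient of the Verma module $M(\Lambda)$. Our proof compares two recursions. It would be interesting to construct the forms directly from singular vectors.

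\medskip\noindent
{\bf 2.} The proof of Theorem \ref{main} realizes each $\pi_j$ separately on a leg. So Theorem \ref{quiver} also gives the number of forms which transform by a character under a product $\prod_aGL_{n_a}(F)$ mapped block diagonally into the group of each $\pi_j$. One replaces $o$ by vertices $o_a$, joins $o_a$ to the end of a leg once for each occurrence of the block $a$, and restricts the characters $\chi_r$ accordingly. This includes linear periods, and the branching problem from $GL_{n+1}$ to $GL_n$, for irreducible degenerate principal series.

\medskip\noindent
{\bf 3.} Irreducibility was used only to reorder the blocks. The formula of Theorem \ref{main} therefore holds for all reducible degenerate principal series induced in dominant order. It cannot hold for arbitrary orders, as the higher multiplicities found in \cite{ok}, \cite{bc} and \cite{c2} show. The method also leaves open the case of the Speh representations of $GL_n(\mathbb R)$, which are not induced from characters.

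\end{document}
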